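\documentclass{amsart}
\usepackage{amssymb, amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\comp}{\operatorname{comp}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Complex}{\mathbb{C}}
\newcommand{\Integers}{\mathbb{Z}}
\newcommand{\Sphere}{\mathbb{S}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Pol}{\mathcal{P}}

\title[Lower bounds on the number of resonances]
{Polynomial lower bounds on the number of resonances for real-valued potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a nonzero, bounded, compactly supported, real-valued potential on
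$\Real^d$. For even $d\geq 4$ we prove that on each nonphysical sheet the
resonance counting function is not $o(r^{d-3})$, and is at least
$c(r/\log r)^{d-3}$ for all large $r$. For $d=2$ it is not $o(r)$ on any
nonphysical sheet. For $d=3$ and $d=5,9,13,\dots$ we show that the counting
function is not $o(r)$. In dimensions $5,9,13,\dots$ this answers the question
of Smith and Zworski whether every such $V$ has infinitely many resonances. In
dimensions $7,11,15,\dots$ we answer it except for potentials of one critical
Sobolev regularity.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the number of resonances which a nonzero potential
$V\in L^\infty_{\comp}(\Real^d;\Real)$, $d\geq 2$, is forced to have.
Christiansen \cite{ch-none} showed that a complex-valued potential may have none
away from the origin, so any lower bound has to make use of the fact that $V$ is
real. Our main result is a lower bound of order $r^{d-3}$ in even dimensions, to
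be compared with the upper bound of order $r^d$. It holds on every nonphysical
sheet and needs no assumption of smoothness, sign, symmetry or genericity. The
bounds in the literature which apply to all such $V$ are of roughly logarithmic
size. We also prove linear lower bounds when $d=2$, $d=3$ or $d\equiv 1 \pmod 4$,
again for all $V$, and polynomial lower bounds for rough potentials in odd
dimensions.

We write $\Delta=-\sum\partial_{x_j}^2$ and
$R_V(\lambda)=(\Delta+V-\lambda^2)^{-1}$ for $0<\arg\lambda<\pi$. The operator
$R_V(\lambda):L^2_{\comp}\to H^2_{\loc}$ continues meromorphically to $\Complex$
when $d$ is odd, and to the logarithmic cover $\Lambda$ of
$\Complex\setminus\{0\}$ when $d$ is even. Its poles are the resonances. We always
repeat them according to multiplicity, which at $\lambda_0\neq 0$ is the rank of
$\oint_{\lambda_0}R_V(\lambda)2\lambda\,d\lambda$. General references are
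\cite{dz,zw-survey}.

For odd $d$, let $N_V(r)$ be the number of resonances of modulus at most $r$. Then
$N_V(r)=O(r^d)$ \cite{zw-upper}, and the exponent $d$ is attained for generic
potentials \cite{ch-hi-odd,dinh-vu}. For potentials of fixed sign there are lower
bounds of order $r^{d-1}$ \cite{lp,vasy}. Every nonzero
$V\in C_c^\infty(\Real^d;\Real)$ has infinitely many resonances \cite{sb-zw}, and
S\'a Barreto \cite{sb-odd}, improving on \cite{ch-lower}, showed that such $V$
satisfy
\begin{equation}\label{eq:linear}
\limsup_{r\to\infty}\frac{N_V(r)}{r}>0.
\end{equation}
For nonzero $V\in L^\infty_{\comp}(\Real^d;\Real)$, Smith and Zworski \cite{sm-zw}
proved that there is at least one resonance, and that there are infinitely many if
$V\in H^{(d-3)/2}$. Whether there are always infinitely many when $d\geq5$ was left
open there; see also \cite{zw-survey}.

For even $d$ and $m\in\Integers$, let
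$\Lambda_m=\{m\pi<\arg\lambda<(m+1)\pi\}$. We move the resonances on $\Lambda_m$ to
the upper half plane, discard the small ones, and set
\begin{gather*}
\Res_m=\{\lambda:\ 0<\arg\lambda<\pi,\ |\lambda|>1,\
e^{im\pi}\lambda \text{ is a resonance}\},\\
N_{V,m}(r)=\#\{\lambda\in\Res_m:\ |\lambda|\leq r\}.
\end{gather*}
Again $N_{V,m}(r)=O(r^d)$ \cite{vodev-even,vodev-2}. For $m\neq0$ the order of
growth is known to be $d$ for generic potentials \cite{ch-hi-even,cunningham}, and
for potentials of fixed sign which are bounded away from zero on a ball
\cite{ch-sign}. The results for arbitrary nonzero real $V$ concern the number
$\tilde N_V(r)$ of resonances with $1/r<|\lambda|<r$ and $|\arg\lambda|<\log r$.
For smooth $V$ and $p>1$, S\'a Barreto \cite{sb-even} ($d\geq4$) and Chen
\cite{chen} ($d=2$) showed that $\tilde N_V(r)$ is not
$O(\log r\,(\log\log r)^{-p})$. For bounded $V$, Christiansen \cite{ch-rigid}
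showed that it is not $O((\log r)^{1-\epsilon})$, under a hypothesis at zero energy
if $d=4$. These results do not place a resonance on any prescribed sheet.

With $\hat V(\xi)=\int e^{-ix\cdot\xi}V(x)dx$ and $|\Sphere^0|=2$, define
$$\gamma(V)=\frac{|\Sphere^{d-2}|}{4(2\pi)^{2d-2}}
\int_{\Real^d}\frac{\hat V(\xi)\hat V(-\xi)}{|\xi|}\,d\xi .$$
If $V$ is real-valued and nonzero, then $\gamma(V)>0$.

\begin{theorem}\label{t:even}
Let $d$ be even, let $V\in L^\infty_{\comp}(\Real^d;\Real)$ be nonzero, and let
$m\in\Integers\setminus\{0\}$. If $d\geq4$, then
$$\limsup_{r\to\infty}\frac{N_{V,m}(r)}{r^{d-3}}\geq\frac{m^2\gamma(V)}{2\pi}>0
\qquad\text{and}\qquad
\liminf_{r\to\infty}\frac{N_{V,m}(r)}{(r/\log r)^{d-3}}>0.$$
If $d=2$, then $\limsup_{r\to\infty}N_{V,m}(r)/r>0$.
\end{theorem}

For $d\geq4$ this comes from a trace formula which involves only the sheets
$\Lambda_m$ and $\Lambda_{-m}$, and which holds for complex-valued potentials too.
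In the union $\Res_m\cup\Res_{-m}$ multiplicities are added.

\begin{theorem}\label{t:trace}
Let $d\geq4$ be even, $V\in L^\infty_{\comp}(\Real^d;\Complex)$, and
$m\in\Integers\setminus\{0\}$. Then, uniformly for $r\geq1$ and integers
$n\geq d+1$,
$$\sum_{\lambda\in\Res_m\cup\Res_{-m}}\Big(1-\frac{i\lambda}{r}\Big)^{-n}
=\frac{(-1)^{d/2}m^2\gamma(V)}{\pi}\binom{n-1}{d-3}^{-1}r^{d-3}+O(nr^{d-4}).$$
\end{theorem}

If $V$ is real, the map $\lambda\mapsto-\overline\lambda$ takes $\Res_m$ to
$\Res_{-m}$. So for even $d\geq4$ the resonances on any one nonphysical sheet
determine the $\dot H^{-1/2}$ norm of $V$. For complex $V$ with $\gamma(V)\neq0$,
our proof gives the bounds of Theorem \ref{t:even} for
$\frac12(N_{V,m}+N_{V,-m})$, with $|\gamma(V)|$ in place of $\gamma(V)$. In even
dimensions, then, all potentials without resonances lie on the quadric $\gamma=0$.
For the examples of \cite{ch-none} this can be seen directly: $\gamma$ is a
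rotation-invariant quadratic form, and a rotation through an angle $\phi$
multiplies those potentials by $e^{ik\phi}$ with $k\neq0$.

The exponent $d-3$ arises as follows. Write the scattering matrix as
$I+A(\lambda)$. The resonances on $\Lambda_{\pm m}$ correspond to the zeros of
$\det(I-m^2A(\lambda)^2)$ in the upper half plane \cite{ch-hi-even}. At both ends of
the real axis the logarithm of this function behaves like
$m^2\gamma(V)|\lambda|^{d-3}$. Since $d-3$ is odd, the two asymptotic expressions
are not analytic continuations of one another, and the zeros have to make up the
difference. That a term of the wrong parity in a trace forces many resonances is an
idea found in \cite{sj-zw}. In even dimensions Christiansen \cite{ch-sharp} used a
Poisson formula to obtain a sharp lower bound for obstacles and for many metric
perturbations. What we add is the observation that on each sheet the total
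scattering cross section supplies such a term.

We turn to odd dimensions.

\begin{theorem}\label{t:odd}
Let $d\geq3$ be odd and let $V\in L^\infty_{\comp}(\Real^d;\Real)$ be nonzero.
Suppose that $d=3$, or $d\equiv1\pmod4$, or $V\in H^{(d-4)/2}(\Real^d)$. Then
$\limsup_{r\to\infty}N_V(r)/r>0$.
\end{theorem}

\begin{theorem}\label{t:rough}
Let $d\geq5$ be odd, $V\in L^\infty_{\comp}(\Real^d;\Real)$, and $0<s<(d-4)/2$. If
$V\notin H^s(\Real^d)$, then
$$\limsup_{r\to\infty}\frac{\log N_V(r)}{\log r}\geq d-4-2s.$$
\end{theorem}

Both proofs build on the method of \cite{sm-zw}, which reads the regularity of $V$
from the heat trace. The new point in Theorem \ref{t:odd} is a comparison of signs.
A sparse set of resonances makes a positive contribution to the remainder in the
heat expansion, whereas for $d\equiv1\pmod 4$ the singularities of $V$ can only make
a negative one.

Theorems \ref{t:even}, \ref{t:odd} and \ref{t:rough} together give

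\begin{cor}\label{c:infinite}
Let $d\geq2$ and let $V\in L^\infty_{\comp}(\Real^d;\Real)$ be nonzero. Then
$\Delta+V$ has infinitely many resonances, except possibly when both of the
following hold: $d\in\{7,11,15,\dots\}$, and $V$ belongs to $H^s$ for every
$s<(d-4)/2$ but not for $s=(d-4)/2$.
\end{cor}

We have not been able to exclude this last case, in which the two signs agree. Nor
do we reach the exponent $d$, which one may expect to be the true order of growth of
$N_V$ and $N_{V,m}$ for every nonzero real $V$.

\section{Proof of Theorems \ref{t:even} and \ref{t:trace}}\label{s:even}

In this section $d$ is even, and $V\in L^\infty_{\comp}(\Real^d;\Complex)$ and
$m\neq0$ are fixed. Constants may depend on both. Let $B$ be an open ball centered
at $0$ which contains $\supp V$. We regard $R_0(\lambda)$ as an operator on
$L^2(B)$, and define $E(\lambda):L^2(B)\to L^2(\Sphere^{d-1})$ by
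$$(E(\lambda)f)(\omega)=\int_Be^{-i\lambda x\cdot\omega}f(x)dx.$$
Set $\kappa=\frac12(2\pi)^{1-d}$. For $0\leq\arg\lambda\leq\pi$, $|\lambda|\geq1$
and $k\in\Integers$ we have
\begin{equation}\label{eq:free}
\|R_0(\lambda)\|\leq\frac{C}{|\lambda|},\qquad
R_0(e^{ik\pi}\lambda)=R_0(\lambda)
-ik\kappa\lambda^{d-2}E(\overline\lambda)^*E(\lambda);
\end{equation}
see \cite{agmon} and \cite[Section 2]{ch-hi-even}. Hence, if $r_0>1$ is large,
$$A(\lambda)=-i\kappa\lambda^{d-2}E(\lambda)(I+VR_0(\lambda))^{-1}
VE(\overline\lambda)^*$$
is a holomorphic family of trace class operators near the closure of
$$\Omega=\{\lambda\in\Complex:\ \Im\lambda>0,\ |\lambda|>r_0\}.$$
By (\ref{eq:free}) and the cyclicity of the determinant,
$$\det(I+kA(\lambda))
=\det\big((I+VR_0(\lambda))^{-1}(I+VR_0(e^{ik\pi}\lambda))\big).$$
For $k\neq0$ the zeros of this function in $\Omega$ agree with $\Res_k$, including
multiplicities, up to finitely many points; see \cite[Section 2]{ch-hi-even} or
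\cite[Section 2]{cunningham}. So, up to finitely many points,
$\Res_m\cup\Res_{-m}$ is the set of zeros in $\Omega$ of
$$G(\lambda)=\det(I+mA(\lambda))\det(I-mA(\lambda))=\det(I-m^2A(\lambda)^2).$$

We recall the standard bound
\begin{equation}\label{eq:upper}
\log|G(\lambda)|\leq C|\lambda|^d,\qquad\lambda\in\overline\Omega.
\end{equation}
To obtain it, replace the exponential in $E(\lambda)$ by its Taylor polynomial of
degree $k$. This gives an operator of rank $O(k^{d-1})$, with an error of norm at
most $e^{C|\lambda|-k}$. Thus the $j$th singular value of $A(\lambda)$ is at most
$\exp(C|\lambda|-j^{1/(d-1)}/C)$, and (\ref{eq:upper}) follows from Weyl's
inequality.

\begin{lemma}\label{l:real}
For real $\lambda$ with $|\lambda|\to\infty$ we have
$\|A(\lambda)\|=O(|\lambda|^{-1})$ and
$$\tr\log(I-m^2A(\lambda)^2)
=|\lambda|^{d-3}\big(m^2\gamma(V)+\varepsilon(\lambda)\big),$$
where $\varepsilon(\lambda)=O(|\lambda|^{-1})$ if $d\geq4$ and
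$\varepsilon(\lambda)=o(1)$ if $d=2$. The logarithm is defined by its power series.
\end{lemma}

\begin{proof}
Taking $k=1$ and $\lambda>0$ in (\ref{eq:free}), and noting that
$\|E(-\lambda)\|=\|E(\lambda)\|$, we get
\begin{equation}\label{eq:E}
\|E(\lambda)\|^2\leq C|\lambda|^{1-d},\qquad\lambda\in\Real,\ |\lambda|\geq1.
\end{equation}
The Hilbert--Schmidt norm of $E(\lambda)$ does not depend on $\lambda\in\Real$. Let
$A_0(\lambda)=-i\kappa\lambda^{d-2}E(\lambda)VE(\lambda)^*$ and let $\|\cdot\|_1$ be
the trace norm. Then
$$\|A\|=O(|\lambda|^{-1}),\qquad\|A-A_0\|=O(|\lambda|^{-2}),\qquad
\|A\|_1+\|A_0\|_1=O(|\lambda|^{d-2}).$$
Since $\tr(A^2-A_0^2)=\tr((A-A_0)(A+A_0))$, it follows that
$$\tr\log(I-m^2A^2)=-m^2\tr A^2+O(\|A\|^3\|A\|_1)
=-m^2\tr A_0^2+O(|\lambda|^{d-4}).$$

The kernel of $A_0$ is $-i\kappa\lambda^{d-2}\hat V(\lambda(\omega-\omega'))$. The
image of the measure $d\omega\,d\omega'$ under
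$(\omega,\omega')\mapsto\eta=\omega-\omega'$ is rotation invariant. Substituting
$|\eta|=2\sin(\theta/2)$, where $\theta$ is the angle between $\omega$ and
$\omega'$, one finds that it equals
$$|\Sphere^{d-2}|\,|\eta|^{-1}(1-|\eta|^2/4)^{(d-3)/2}d\eta,\qquad|\eta|<2.$$
With $\xi=\lambda\eta$ this gives
\begin{equation}\label{eq:born}
-\tr A_0^2=\kappa^2|\Sphere^{d-2}|\,|\lambda|^{d-3}
\int_{|\xi|<2|\lambda|}\frac{\hat V(\xi)\hat V(-\xi)}{|\xi|}
\Big(1-\frac{|\xi|^2}{4\lambda^2}\Big)^{(d-3)/2}d\xi.
\end{equation}
If $d\geq4$, then $|1-(1-u^2)_+^{(d-3)/2}|\leq Cu$ for all $u\geq0$. So the integral
in (\ref{eq:born}) differs from the one in the definition of $\gamma(V)$ by at most
$C|\lambda|^{-1}\|\hat V\|_{L^2}^2$, as required.

If $d=2$, dominated convergence applies to the part of the integral with
$|\xi|\leq|\lambda|$. In polar coordinates the remaining part is seen to be at most
$C\sup_{\tau\geq|\lambda|}\tau\|E(\tau)V\|^2$. This tends to $0$, because the
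operators $\tau^{1/2}E(\tau)$ are uniformly bounded by (\ref{eq:E}) and tend to zero
on the dense subspace $C_c^\infty(B)$.
\end{proof}

By Lemma \ref{l:real} we may increase $r_0$ so that $G$ has no zeros on
$\partial\Omega$. This boundary is a single curve, which we orient from $-\infty$ to
$+\infty$. Let $\ell$ be a continuous logarithm of $G$ along it. Then there are
integers $k_\pm$ such that
\begin{equation}\label{eq:ell}
\ell(\lambda)=2\pi ik_\pm+|\lambda|^{d-3}\big(m^2\gamma(V)+\varepsilon(\lambda)\big)
\quad\text{as }\lambda\to\pm\infty.
\end{equation}

For $r>0$ and an integer $n\geq d+1$, put $\psi_r(\lambda)=(1-i\lambda/r)^{-n}$. When
$\Im\lambda\geq0$,
\begin{equation}\label{eq:psi}
|\psi_r(\lambda)|\leq\Big(1+\frac{|\lambda|^2}{r^2}\Big)^{-n/2},\qquad
|\psi_r'(\lambda)|\leq\frac nr\Big(1+\frac{|\lambda|^2}{r^2}\Big)^{-(n+1)/2}.
\end{equation}
The next lemma is the argument principle for the unbounded region $\Omega$. It uses
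only (\ref{eq:upper}) and the bound $|\ell(\lambda)|\leq C|\lambda|^d$.

\begin{lemma}\label{l:argument}
Let $\{\lambda_j\}$ be the zeros of $G$ in $\Omega$, and let $N(R)$ be the number of
them with $|\lambda_j|\leq R$. Then $N(R)=O(R^d)$, and
\begin{equation}\label{eq:argument}
\sum_j\psi_r(\lambda_j)
=\frac{i}{2\pi}\int_{\partial\Omega}\ell(\lambda)\psi_r'(\lambda)\,d\lambda.
\end{equation}
\end{lemma}

\begin{proof}
Let $u=\log|G|$ and $\nabla^2=4\partial_\lambda\partial_{\overline\lambda}$, so that
$\nabla^2u=2\pi\sum\delta_{\lambda_j}$ in $\Omega$. Let $\partial_\nu$ and
$\partial_\tau$ be the outward normal and the tangential derivatives on
$\partial\Omega$. The Cauchy--Riemann equations give
$\partial_\nu u=\partial_\tau\Im\ell$. By Green's formula and an integration by
parts along $\partial\Omega$, every $\phi\in C_c^\infty(\overline\Omega)$ satisfies
\begin{equation}\label{eq:green}
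2\pi\sum_j\phi(\lambda_j)=\int_\Omega u\,\nabla^2\phi
-\int_{\partial\Omega}\big(\Im\ell\;\partial_\tau\phi
+\Re\ell\;\partial_\nu\phi\big)|d\lambda|.
\end{equation}

Choose a smooth convex function $f$ on $\Real$ which is affine on $(-\infty,-1]$,
vanishes on $[2,\infty)$, and has $f''\geq1$ on $[0,1]$. Then $f\geq0$, and
$f\geq1/2$ on $(-\infty,0]$. Take $\phi(\lambda)=f(\log(|\lambda|/R))$ with $R$
large. We have $\nabla^2\phi=|\lambda|^{-2}f''(\log(|\lambda|/R))\geq0$ and
$|\nabla\phi|\leq C/|\lambda|$, so the boundary term in (\ref{eq:green}) is
$O(R^d)$. Splitting $u$ into its positive and negative parts and using
(\ref{eq:upper}), we obtain
$$2\pi\sum_j\phi(\lambda_j)+\int_\Omega u^-\nabla^2\phi
\leq\int_\Omega u^+\nabla^2\phi+O(R^d)=O(R^d).$$
Therefore $N(R)=O(R^d)$ and
\begin{equation}\label{eq:L1}
\int_{\Omega\cap\{R\leq|\lambda|\leq2R\}}|u|=O(R^{d+2}).
\end{equation}

Now fix $r$ and $n$, and take $\phi(\lambda)=\psi_r(\lambda)\chi(\lambda/R)$, where
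$\chi$ is smooth, equal to $1$ on the unit disc, and supported in the disc of radius
$2$. Then $\nabla^2\phi$ is $O(R^{-n-2})$ and is supported in
$R\leq|\lambda|\leq2R$. By (\ref{eq:L1}), the integral over $\Omega$ in
(\ref{eq:green}) tends to $0$ as $R\to\infty$. In the other two terms we may pass to
the limit by dominated convergence, since $|\phi|\leq C|\lambda|^{-n}$ and
$|\nabla\phi|\leq C|\lambda|^{-n-1}$ uniformly in $R$. Finally,
$\partial_\nu\psi_r=-i\partial_\tau\psi_r$ because $\psi_r$ is holomorphic, and this
gives (\ref{eq:argument}).
\end{proof}

We prove the trace formula first.

\begin{proof}[Proof of Theorem \ref{t:trace}]
Put $\rho=d-3$, a positive odd integer. Since $|\psi_r|\leq1$, the sum in the theorem
differs from the left side of (\ref{eq:argument}) by $O(1)$. By (\ref{eq:ell}),
$\ell(\lambda)=m^2\gamma(V)|\lambda|^\rho+O(|\lambda|^{\rho-1})$ for real $\lambda$
with $|\lambda|\geq r_0$. By (\ref{eq:psi}), the error term here contributes
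$O(nr^{\rho-1})$ to the right side of (\ref{eq:argument}), and integrals over the
semicircle $|\lambda|=r_0$ or over $[-r_0,r_0]$ are $O(n/r)$. Thus, uniformly in $n$
and $r\geq1$, the sum in the theorem equals
$$\frac{im^2\gamma(V)}{2\pi}\int_\Real|\lambda|^\rho\psi_r'(\lambda)d\lambda
+O(nr^{\rho-1}).$$
Because $\rho$ is odd,
$$\int_\Real|\lambda|^\rho\psi_r'(\lambda)d\lambda
=\int_0^{+\infty}\lambda^\rho\psi_r'(\lambda)d\lambda
+\int_0^{-\infty}\lambda^\rho\psi_r'(\lambda)d\lambda.$$
By (\ref{eq:psi}), both rays may be rotated to the positive imaginary axis. With
$\lambda=irs$, each of the two integrals becomes
$$-(ir)^\rho\rho\int_0^\infty s^{\rho-1}(1+s)^{-n}ds
=-(ir)^\rho\binom{n-1}{\rho}^{-1}.$$
The theorem follows, as $-i^{\rho+1}=(-1)^{d/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:even}]
Let $c=m^2\gamma(V)$, and let $\lambda_j$ and $N$ be as in Lemma \ref{l:argument}.
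Since $V$ is real, $R_V(e^{i\pi}\overline\lambda)=R_V(\lambda)^*$ on $\Lambda$. So
$\Res_{-m}=-\overline{\Res_m}$ and $N(r)=2N_{V,m}(r)+O(1)$. From now on we use only
that $c\neq0$.

Suppose that $d\geq4$, and let $\rho=d-3$. Theorem \ref{t:trace} remains true when
the sum is taken over $\{\lambda_j\}$. Assume that $N(r)\leq Lr^\rho$ for all large
$r$. Take $n=d+1$ and set
$b=\int_0^\infty s^{\rho-1}(1+s)^{-n}ds=\rho^{-1}\binom{n-1}{\rho}^{-1}$. For
$\Im\lambda>0$,
$$\int_0^\infty\psi_r(\lambda)r^{-\rho-1}dr=b\,(-i\lambda)^{-\rho},$$
by a change of variables when $\lambda$ is imaginary and by analytic continuation in
general. Since $|\psi_r(\lambda)|\leq\min(1,r^n/|\lambda|^n)$,
\begin{multline*}
\Big|\int_1^R\sum_j\psi_r(\lambda_j)\frac{dr}{r^{\rho+1}}
-b\sum_{|\lambda_j|\leq R}(-i\lambda_j)^{-\rho}\Big|\\
\leq\sum_j|\lambda_j|^{-n}+\frac{N(R)}{R^{\rho}}
+R^{n-\rho}\sum_{|\lambda_j|>R}|\lambda_j|^{-n}=O(1).
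\end{multline*}
By Theorem \ref{t:trace} the integral on the left is
$(-1)^{d/2}\pi^{-1}c\rho b\log R+O(1)$. Hence
$$\frac{|c|\rho}{\pi}\log R\leq\sum_{|\lambda_j|\leq R}|\lambda_j|^{-\rho}+O(1)
\leq L\rho\log R+O(1).$$
So $L\geq|c|/\pi$, which proves the first inequality of the theorem.

For the second, let $n$ be the least integer with $n\geq d+1+2d\log_2r$. If
$|\lambda_j|>r$, then (\ref{eq:psi}) gives
$|\psi_r(\lambda_j)|\leq r^{-d}(r/|\lambda_j|)^{d+1}$. As $N(R)=O(R^d)$, the sum of
these terms is $O(1)$. Each of the other terms has modulus at most $1$. Thus Theorem
\ref{t:trace} yields
$$N(r)\geq\frac{|c|}{\pi}\Big(\frac rn\Big)^\rho-Cnr^{\rho-1},$$
and the second inequality follows because $n=O(\log r)$.

It remains to treat $d=2$. Take $n=3$, so that
$\psi_r'(\lambda)=3ir^{-1}(1-i\lambda/r)^{-4}$, and insert (\ref{eq:ell}) in
(\ref{eq:argument}). The semicircle contributes $O(1/r)$. The constants
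$2\pi ik_\pm$ contribute $k_+\psi_r(r_0)-k_-\psi_r(-r_0)=k_+-k_-+O(1/r)$. Also
$$\int_{\lambda\in\Real,\,|\lambda|>r_0}\frac{c+\varepsilon(\lambda)}{|\lambda|}
\Big(1-\frac{i\lambda}{r}\Big)^{-4}d\lambda=(2c+o(1))\log r.$$
Writing $w_j=-i\lambda_j$, we find that as $r\to\infty$
\begin{equation}\label{eq:two}
\sum_j\Big(1+\frac{w_j}{r}\Big)^{-3}
=k_+-k_--\Big(\frac{3c}{\pi}+o(1)\Big)\frac{\log r}{r}.
\end{equation}
A finite sum on the left would be a constant plus $O(1/r)$. So there are infinitely
many $w_j$.

Suppose that $N(r)=o(r)$. Note that $\Re w_j>0$, so that
$|r+w_j|\geq\max(r,|w_j|)$. The series
$$F(r)=\sum_j\Re\Big(\frac1{r+w_j}-\frac1{w_j}\Big)$$
converges and may be differentiated term by term. By (\ref{eq:two}),
$F''(r)=O(r^{-3})$, and so $F(r)=a_1r+a_0+O(1/r)$ for some constants $a_0$, $a_1$. On
the other hand,
$$\Big|F(r)+\sum_{|w_j|\leq r}\Re\frac1{w_j}\Big|
\leq\frac{N(r)}r+r\sum_{|w_j|>r}|w_j|^{-2}=o(1).$$
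The sum on the left is $O(\log r)$. Hence $a_1=0$, and $\sum_j\Re(1/w_j)$ converges
to $-a_0$. It follows that
$$\sum_j\Re\frac r{r+w_j}=r(F(r)-a_0)=O(1).$$
Every term of this sum is positive and tends to $1$ as $r\to\infty$. So there are
only finitely many $w_j$, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{t:odd} and \ref{t:rough}}\label{s:odd}

In this section $d\geq3$ is odd, $V\in L^\infty_{\comp}(\Real^d;\Real)$, and
$\mu=(d-5)/2$. We compare two descriptions of the heat trace
$$H(t)=\tr\big(e^{-t(\Delta+V)}-e^{-t\Delta}\big)$$
as $t\downarrow0$, one in terms of $V$ and one in terms of the resonances. Let $\Pol$
be the space of finite linear combinations of $t^{-1/2},t^{-3/2},t^{-5/2},\dots$. The
letter $P$ stands for an element of $\Pol$ which may change from line to line.

For an integer $n\geq0$ and $V\in H^n$, set
$$D_n(t)=\int_{\Real^d}|\xi|^{2n}\min(1,t|\xi|^2)\,|\hat V(\xi)|^2d\xi.$$
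By dominated convergence, $D_n(t)=o(1)$, and $D_n(t)=o(t^{1/2})$ if
$V\in H^{n+1/2}$. If $D_n(t)=O(t)$, then $V\in H^{n+1}$ by monotone convergence. If
$D_n(t)=O(t^\theta)$ with $0<\theta<1$, then
$\int_{|\xi|>R}|\xi|^{2n}|\hat V|^2d\xi=O(R^{-2\theta})$, and so $V\in H^s$ for all
$s<n+\theta$.

The first lemma is a form of the expansion of Smith and Zworski \cite{sm-zw}. We give
a proof, along their lines, since we need the sign of the remainder.

\begin{lemma}\label{l:heat}
If $d=3$, then $H(t)=P(t)+O(t^{1/2})$. If $d\geq5$, $n$ is an integer with
$0\leq n\leq\mu$, and $V\in H^n$, then
$$H(t)=P(t)+t^{n-\mu-1/2}\big((-1)^{n+1}J_n(t)+O(t)\big),$$
where $C^{-1}D_n(t)\leq J_n(t)\leq CD_n(t)$ for some $C>0$.
\end{lemma}

\begin{proof}
Let $b(s)$, $0\leq s\leq1$, be the Brownian bridge in $\Real^d$ whose coordinates
have covariance $2(\min(s,s')-ss')$. Expanding the exponential in the Feynman--Kac
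formula \cite{simon} gives
\begin{equation}\label{eq:fk}
H(t)=(4\pi t)^{-d/2}\sum_{k\geq1}\frac{(-t)^k}{k!}M_k(t),
\end{equation}
where
\begin{gather*}
M_k(t)=\int_{[0,1]^k}\mathbb E\,
\Phi_k\big(\sqrt t\,b(s_1),\dots,\sqrt t\,b(s_k)\big)ds,\\
\Phi_k(y_1,\dots,y_k)=\int_{\Real^d}\prod_{j=1}^kV(x+y_j)\,dx.
\end{gather*}
Here $M_1=\int V$ and $|M_k|\leq\|V\|_{L^1}\|V\|_{L^\infty}^{k-1}$. This proves the
assertion for $d=3$.

Let $d\geq5$, and note that $2-d/2=-\mu-1/2$. We claim that the derivatives of
$\Phi_k$ of order at most $2n$ are bounded. This is clear if $n=0$. For $n\geq1$ and
smooth $V$, such a derivative has the form
$\int\prod_j\partial^{\alpha_j}V(x+y_j)dx$ with $\sum|\alpha_j|\leq2n$. At most one
$|\alpha_j|$ exceeds $n$, and after integrating by parts we may assume that none
does. The Gagliardo--Nirenberg inequality
$$\|\partial^\alpha V\|_{L^{2n/|\alpha|}}
\leq C\|V\|_{L^\infty}^{1-|\alpha|/n}\|V\|_{H^n}^{|\alpha|/n},
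\qquad|\alpha|\leq n,$$
and H\"older's inequality bound the integral in terms of $k$, $\|V\|_{L^\infty}$,
$\|V\|_{H^n}$ and the diameter of $\supp V$. The claim follows by mollifying $V$.

Thus $\Phi_k(y)$ is a polynomial plus $O(|y|^{2n})$. Terms of odd degree have
expectation zero, so $M_k(t)$ is a polynomial in $t$ plus $O(t^n)$. We use this for
$3\leq k<n+3$, and the bound on $|M_k|$ for $k\geq n+3$. Since $n\leq\mu$, the terms
of (\ref{eq:fk}) with $k\neq2$ add up to $P(t)+O(t^{n-\mu+1/2})$.

The coordinates of $b(s_1)-b(s_2)$ have variance $2v(1-v)$, where $v=|s_1-s_2|$. By
Plancherel's theorem and the symmetry $v\mapsto1-v$,
$$M_2(t)=(2\pi)^{-d}\int_{\Real^d}\int_0^1e^{-tv(1-v)|\xi|^2}dv\,
|\hat V(\xi)|^2d\xi.$$
In this we insert Taylor's formula
$$e^{-a}=\sum_{j=0}^n\frac{(-a)^j}{j!}
+\frac{(-1)^{n+1}}{n!}\int_0^a(a-u)^ne^{-u}du,\qquad a=tv(1-v)|\xi|^2.$$
The polynomial part contributes an element of $\Pol$ to $H$, because $V\in H^n$ and
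$n\leq\mu$. The last integral lies between two positive multiples of $a^n\min(1,a)$.
So its integral over $v$ lies between two positive multiples of
$t^n|\xi|^{2n}\min(1,t|\xi|^2)$, and this gives the term $J_n$.
\end{proof}

Now let $\{\lambda_j\}$ denote the nonzero resonances, and put $y_j=-\Im\lambda_j$.
As $V$ is real, $y_j\neq0$. Only finitely many $y_j$ are negative, and for these
$-y_j^2$ are the negative eigenvalues of $\Delta+V$. Let $s_V(\lambda)$ be the
determinant of the scattering matrix, which has modulus one on $\Real$. We use two
known results, for which see \cite[Chapter 3]{dz} and \cite{zw-poisson,sm-zw}. The
first is the Birman--Krein formula
\begin{equation}\label{eq:bk}
H(t)=\frac1{2\pi i}\int_0^\infty e^{-t\lambda^2}
\frac{s_V'(\lambda)}{s_V(\lambda)}d\lambda+\sum_{y_j<0}e^{ty_j^2}+\beta.
\end{equation}
Here $\beta\geq0$ is a constant, which is positive if $R_V$ has a pole at $0$. The
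second is the factorization
\begin{equation}\label{eq:factor}
s_V(\lambda)=\pm e^{g(\lambda)}
\prod_j\frac{W_p(-\lambda/\lambda_j)}{W_p(\lambda/\lambda_j)},\qquad
W_p(z)=(1-z)\exp\Big(\sum_{k=1}^p\frac{z^k}k\Big),
\end{equation}
where $p=d$ and $g$ is an odd polynomial. If $\sum|\lambda_j|^{-p-1}<\infty$ for a
smaller integer $p\geq0$, then (\ref{eq:factor}) holds for that $p$ with another odd
polynomial $g$.

\begin{lemma}\label{l:res}
For an integer $0\leq p\leq d$ and $z\in\Complex\setminus\Real$, let
$$h_p(z)=\frac1{2\pi}\int_\Real e^{-x^2}\,\Im\frac{(x/z)^p}{z-x}\,dx.$$
Then $|h_p(z)|\leq C\min(|z|^{-p},|z|^{-p-1})$. If $\sum|\lambda_j|^{-p-1}<\infty$,
then
\begin{equation}\label{eq:res}
H(t)=P(t)+\sum_jh_p(\sqrt t\,\lambda_j)+\sum_{y_j<0}e^{ty_j^2}+\beta.
\end{equation}
\end{lemma}

\begin{proof}
We estimate the integral of the absolute value of the integrand. We have
\begin{equation}\label{eq:split}
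\frac{(x/z)^p}{z-x}=\frac1{z-x}-\sum_{0\leq k<p}\frac{x^k}{z^{k+1}},\qquad
\int_\Real\Big|\Im\frac1{z-x}\Big|dx=\pi.
\end{equation}
This gives the bound $C|z|^{-p}$ for $|z|\leq1$. Let $|z|\geq1$. Where
$|x|\leq|z|/2$ we have $|(x/z)^p/(z-x)|\leq2|x|^p|z|^{-p-1}$. Where $|x|>|z|/2$, the
sum in (\ref{eq:split}) is $O(|x|^p|z|^{-p-1})$, and the term $1/(z-x)$ contributes
at most $e^{-|z|^2/4}$ to the integral. This gives the bound $C|z|^{-p-1}$.

Put $f_j(\lambda)=(\lambda/\lambda_j)^p/(\lambda_j-\lambda)$. The logarithmic
derivative of $W_p(\lambda/\lambda_j)$ is $-f_j(\lambda)$, and $s_V'/s_V$ is
imaginary on $\Real$. So (\ref{eq:factor}) gives
$$\frac1i\frac{s_V'(\lambda)}{s_V(\lambda)}
=\Im g'(\lambda)+\sum_j\Im\big(f_j(\lambda)+f_j(-\lambda)\big),
\qquad\lambda\in\Real.$$
We substitute this in (\ref{eq:bk}). The even polynomial $\Im g'$ produces an element
of $\Pol$, and the estimates above allow us to integrate the series term by term.
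\end{proof}

Theorem \ref{t:rough} follows from the two lemmas, and it is used in the proof of
Theorem \ref{t:odd}.

\begin{proof}[Proof of Theorem \ref{t:rough}]
If the conclusion fails, then $N_V(r)=O(r^\rho)$ for some $\rho\notin\Integers$ with
$0<\rho<d-4-2s$. Let $p$ be the integer part of $\rho$, and set
$\sigma=(d-4-\rho)/2$. Then $\sigma\notin\Integers$ and $s<\sigma<\mu+1/2$. Summing
the bound on $h_p$ over dyadic annuli, we obtain from Lemma \ref{l:res}
$$H(t)=P(t)+O(t^{-\rho/2})=P(t)+O(t^{\sigma-\mu-1/2}).$$
Suppose that $V\in H^n$ for an integer $n$ with $0\leq n<\sigma$, as is the case for
$n=0$. Then $n\leq\mu$, and Lemma \ref{l:heat} gives
$$J_n(t)=t^{\mu+1/2-n}P(t)+O(t)+O(t^{\sigma-n}).$$
The first term on the right is a finite combination of integer powers of $t$. It
tends to $0$, since all the other terms do, and so it is $O(t)$. Hence
$D_n(t)=O(t^{\min(1,\sigma-n)})$. If $n+1<\sigma$, then $V\in H^{n+1}$ and we repeat
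the argument. After finitely many steps we have $n<\sigma<n+1$ and
$D_n(t)=O(t^{\sigma-n})$. Since $s<\sigma$ this implies that $V\in H^s$, contrary to
assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:odd}]
Assume that $N_V(r)=o(r)$, and set
$$\Sigma(t)=\frac1{2\sqrt\pi}\sum_{|\lambda_j|\leq t^{-1/2}}
\frac{y_j}{|\lambda_j|^2}.$$
Then $\Sigma(t)=O(\log(1/t))$, and $\Sigma$ is bounded below since all but finitely
many $y_j$ are positive. By (\ref{eq:split}),
\begin{gather}
h_1(\sqrt t\,\lambda_j)
=h_0(\sqrt t\,\lambda_j)-\frac{y_j}{2\sqrt{\pi t}\,|\lambda_j|^2},\label{eq:h1}\\
h_0(\sqrt t\,\lambda_j)=\frac1{2\pi}\int_\Real e^{-t\lambda^2}
\frac{y_j}{|\lambda-\lambda_j|^2}\,d\lambda.\label{eq:h0}
\end{gather}
We apply Lemma \ref{l:res} with $p=1$. For $|\lambda_j|\leq t^{-1/2}$ we use
(\ref{eq:h1}) and $|h_0|\leq1/2$, and for the other $j$ we use
$|h_1(z)|\leq C|z|^{-2}$. Since $N_V(r)=o(r)$, this gives
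\begin{equation}\label{eq:sumh1}
\sum_jh_1(\sqrt t\,\lambda_j)=-t^{-1/2}\big(\Sigma(t)+o(1)\big),
\end{equation}
and therefore
\begin{equation}\label{eq:Sigma}
H(t)=P(t)-t^{-1/2}\big(\Sigma(t)+o(1)\big).
\end{equation}

We first show that $V\in H^\mu$ when $d\geq5$. There is nothing to prove if $d=5$ or
if $V\in H^{(d-4)/2}$. In the remaining case $d\equiv1\pmod4$ and $d\geq9$, so $\mu$
is even and $\mu\geq2$. By Theorem \ref{t:rough}, $V\in H^{\mu-1}$. Comparing
(\ref{eq:Sigma}) with Lemma \ref{l:heat} for $n=\mu-1$, we get
$$t^{-1}J_{\mu-1}(t)+\Sigma(t)=t^{1/2}P(t)+O(1).$$
The left side is $o(1/t)$, so $t^{1/2}P(t)$, which is a polynomial in $1/t$, is
constant. As $\Sigma$ is bounded below, $D_{\mu-1}(t)=O(t)$. Thus $V\in H^\mu$.

Put $K(t)=0$ if $d=3$, and $K(t)=(-1)^{\mu+1}t^{-1/2}J_\mu(t)$ if $d\geq5$. By Lemma
\ref{l:heat},
\begin{equation}\label{eq:K}
H(t)=P(t)+K(t)+O(t^{1/2}),\qquad K(t)=o(t^{-1/2}).
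\end{equation}
If $d\equiv1\pmod4$, then $K\leq0$. If $V\in H^{(d-4)/2}=H^{\mu+1/2}$, then
$K(t)\to0$. So under each of the three hypotheses of the theorem,
\begin{equation}\label{eq:sign}
\limsup_{t\downarrow0}K(t)\leq0.
\end{equation}

By (\ref{eq:Sigma}) and (\ref{eq:K}), $\Sigma(t)$ is a polynomial in $1/t$ plus
$o(1)$. Being $O(\log(1/t))$, it has a finite limit $\Sigma_0$, and so
$\sum_jy_j/|\lambda_j|^2$ converges absolutely. By (\ref{eq:h1}) we may define
$$Z(t)=\sum_jh_0(\sqrt t\,\lambda_j)+\sum_{y_j<0}e^{ty_j^2}+\beta,$$
and $H-Z\in\Pol$ by (\ref{eq:res}). Moreover (\ref{eq:h1}) and (\ref{eq:sumh1}) show
that
$$Z(t)=t^{-1/2}\big(\Sigma_0-\Sigma(t)+o(1)\big)=o(t^{-1/2}).$$
The only element of $\Pol$ which is $o(t^{-1/2})$ is zero. Hence (\ref{eq:K}) gives
$$Z(t)=K(t)+O(t^{1/2}).$$

By (\ref{eq:h0}), as $t\downarrow0$ the term $h_0(\sqrt t\,\lambda_j)$ increases to
$1/2$ if $y_j>0$. For each of the finitely many $j$ with $y_j<0$, the sum
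$h_0(\sqrt t\,\lambda_j)+e^{ty_j^2}$ also tends to $1/2$. By monotone convergence,
$$\lim_{t\downarrow0}Z(t)=\tfrac12\,\#\{\lambda_j\}+\beta\in[0,\infty].$$
In view of (\ref{eq:sign}) this limit is $0$. So there are no nonzero resonances and
$\beta=0$, which means that $R_V$ has no poles at all. This contradicts the theorem
of Smith and Zworski \cite{sm-zw} that, for odd $d$ and nonzero
$V\in L^\infty_{\comp}(\Real^d;\Real)$, $R_V$ has at least one pole.
\end{proof}

\end{document}
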